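\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Margulis Tubes and Schoen's Eigenvalue Estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schoen proved that the first eigenvalue of a closed manifold of pinched
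negative curvature and dimension at least three is at least a constant times
the inverse square of the volume. We show that in dimensions four and higher
the pinching is unnecessary. More generally, we prove a lower bound for the
Cheeger constant of every closed manifold of dimension $n\geq4$ with
$-1\leq\sec\leq0$, in terms of the volume and the length of the shortest
closed geodesic lying on a flat torus. The exponents of both quantities are
optimal, and the estimate is false in dimensions two and three.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{intro}

The first non-zero eigenvalue $\lambda_1(M)$ of the Laplacian on a closed
negatively curved manifold $M$ has been studied extensively. On hyperbolic
surfaces of a fixed genus it can be made arbitrarily small, by shrinking a
separating geodesic. Schoen \cite{Schoen} discovered that higher dimensions
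are different: if $M$ has dimension $n\geq3$ and $-1\leq\sec\leq-\kappa^2<0$,
then
\begin{equation}\label{e.schoen}
 \lambda_1(M)\geq \frac{c(n,\kappa)}{\Vol(M)^2}.
\end{equation}
This estimate has since been extended to manifolds of finite volume
\cite{DR,Dodziuk}, and the small eigenvalues have been analysed further
through the thick--thin decomposition \cite{BCD,Ham}. All of these results
assume a negative upper bound for the curvature, and the constant in
\eqref{e.schoen} degenerates as $\kappa\to0$.

By contrast, Gromov's theory \cite{Gromov} of negatively curved manifolds of
bounded volume requires only $-1\leq\sec<0$, provided that $n\geq4$. The same
is true of the bounds for torsion homology due to Bader, Gelander and Sauer
\cite{BaGS}. This raises the following question.

\begin{prob}\label{prob}
If $n\geq4$, does \eqref{e.schoen} hold with a constant which is independent
of $\kappa$?
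\end{prob}

We shall answer it affirmatively, as a special case of an isoperimetric
inequality for all closed manifolds of non-positive curvature. In order to
state this, recall that the \emph{Cheeger constant} of $M$ is
\[
 h(M)=\inf_E\frac{\Area(\partial E)}{\min\{\Vol(E),\Vol(M\setminus E)\}},
\]
where $E$ runs over the non-empty proper open subsets with smooth boundary,
and that $\lambda_1\geq h^2/4$ \cite{Cheeger}. For $\gamma\in\pi_1(M)$, let
$|\gamma|$ be the length of the closed geodesics in its free homotopy class.
Put
\begin{equation}\label{e.tau}
 \tau(M)=\min\Big(\{1\}\cup\big\{|\gamma| : \gamma\neq1
 \text{ lies in a subgroup of $\pi_1(M)$ isomorphic to }\ZZ^2\big\}\Big).
\end{equation}
By the flat torus theorem, $\tau(M)$ is the length of the shortest closed
geodesic on a totally geodesic immersed flat $2$-torus, truncated at $1$.

\begin{thm}\label{main}
For each $n\geq4$ there is $c_n>0$ such that every closed connected
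$n$-manifold with $-1\leq\sec\leq0$ satisfies
\begin{equation}\label{e.main}
 h(M)\geq c_n\frac{\tau(M)^{n-1}}{\Vol(M)},\qquad
 \lambda_1(M)\geq \frac{c_n^2}{4}\,\frac{\tau(M)^{2n-2}}{\Vol(M)^2}.
\end{equation}
\end{thm}

If $\pi_1(M)$ contains no $\ZZ^2$, then $\tau(M)=1$. By Preissmann's theorem
this is always the case in negative curvature.

\begin{cor}\label{cor}
Let $M$ be a closed connected manifold of dimension $n\geq4$ with
$-1\leq\sec<0$. More generally, suppose that $-1\leq\sec\leq0$ and that
$\pi_1(M)$ contains no $\ZZ^2$. Then $h(M)\geq c_n/\Vol(M)$ and
$\lambda_1(M)\geq c_n^2/(4\Vol(M)^2)$.
\end{cor}

The examples in \S\ref{sec.ex} show that the powers of $\Vol(M)$ and of
$\tau(M)$ in \eqref{e.main} are optimal, and that Corollary~\ref{cor} fails
for $n=2,3$.

\begin{rmk}\label{rmk.earlier}
To our knowledge, the best bounds previously available without pinching are
exponentially small in the volume. They come from estimates for the diameter.
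For $-1\leq\sec<0$, Gromov \cite{Gromov} proved that the diameter is at most
$C\Vol(M)^3$ if $4\leq n\leq7$, and at most $C\Vol(M)$ if $n\geq8$. Recently
Qian and Zhang \cite[Theorem 1.7]{QZ} improved this to $C\Vol(M)^2$ for
$n=4,5$ and $C\Vol(M)$ for $n\geq6$, for non-positively curved spaces whose
universal cover contains no flat plane. Combined with the eigenvalue estimate
of Li and Yau \cite{LY}, their result gives
$\lambda_1\geq\exp(-C\Vol(M)^2)$ and $\lambda_1\geq\exp(-C\Vol(M))$
respectively.
\end{rmk}

\subsection{Tubes without Pinching}\label{sec.idea}

Like Schoen, we treat the thick part of $M$ and the Margulis tubes
separately. In pinched curvature the volume element of a tube grows
exponentially with the distance from the core, so that every tube satisfies a
uniform linear isoperimetric inequality. In our situation the volume element
is merely non-decreasing. The isoperimetric constant of a tube can then be as
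small as the reciprocal of its radius $R$.

There are two things to prove. The first is that $R$ is at most linear in the
volume. Tube radii are also estimated in \cite{Gromov,QZ}, but the bounds
there are not linear in low dimensions and they exclude flats. We use a
homological argument. For $n\geq4$ the boundary of a tube lifts to a simply
connected cylinder $S^{n-2}\times\RR$. By rounding the coefficients of a real
cycle in a graph, we show that this cylinder has a cross-section whose
diameter is at most linear in the volume. A cross-section links the axis, so
it cannot lie far from it.

The second point concerns the way in which the two parts are combined. If one
simply propagates the Poincar\'e inequality of the thick part into the tubes,
the constants multiply, and one finds $h^{-1}\leq CR\Vol(M)$. We truncate the
function before propagating, and obtain $h^{-1}\leq C(R+\Vol(M))$ instead.

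The paper is organised as follows. In \S\ref{sec.prelim} we set up the
thick--thin decomposition, allowing for the presence of flats. The radius of a
tube is estimated in \S\ref{sec.radius}, where we also give the examples.
Theorem~\ref{main} is proved in \S\ref{sec.proof}.

\section{Geometric Preliminaries}\label{sec.prelim}

Suppose that $M$ is as in Theorem~\ref{main}. Multiplying the metric by
$\tau(M)^{-2}\geq1$ preserves the curvature bounds, makes $\tau$ equal to $1$,
and multiplies $h\cdot\Vol$ by $\tau(M)^{1-n}$. We may therefore assume,
except in \S\ref{sec.ex}, that
\begin{equation}\label{e.norm}
 \tau(M)=1 .
\end{equation}
The letter $C$ denotes positive constants which depend only on $n$. Balls are
open.

Write $M=X/\Gamma$, with $X$ the universal cover. We assume familiarity with
the geometry of Hadamard manifolds, for which see \cite{BGS,BH}. The group
$\Gamma$ is torsion-free. For $\gamma\neq1$ the displacement function
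$d_\gamma(x)=d(x,\gamma x)$ is convex and $2$-Lipschitz. Its minimum is
$|\gamma|$, this is attained precisely on the axes of $\gamma$, and
$|\gamma^k|=|k||\gamma|$. The function
\[
 \iota=\min_{\gamma\neq1}d_\gamma
\]
descends to $M$, where it is twice the injectivity radius.

\subsection{Short Elements}

Denote by $Z(\gamma)$ the centraliser of $\gamma$ in $\Gamma$. We shall use
the fact that a non-trivial torsion-free group which is virtually cyclic is
infinite cyclic.

\begin{lem}\label{lem.cent}
Let $\gamma\neq1$. Then $Z(\gamma)$ acts cocompactly on each set
$\{d_\gamma\leq t\}$. If $|\gamma|<1$, then $Z(\gamma)$ is infinite cyclic.
\end{lem}

\begin{proof}
Let $F\subset X$ be compact with $\Gamma F=X$. Only finitely many conjugates
$g_i^{-1}\gamma g_i$ move some point of $F$ by at most $t$. If $x\in gF$ and
$d_\gamma(x)\leq t$, then $g^{-1}\gamma g$ is one of these, and so
$x\in Z(\gamma)g_iF$ for some $i$. This proves the first statement.

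The union of the axes of $\gamma$ splits as $Y\times\RR$, with $Y$ a proper
CAT(0) space. The group $Z(\gamma)$ preserves the splitting and acts on $\RR$
by translations, while $\gamma$ acts trivially on $Y$ \cite[II.6.8]{BH}. Hence
$Z(\gamma)/\langle\gamma\rangle$ acts properly and cocompactly on $Y$. By a
theorem of Swenson \cite[Theorem 11]{Swenson}, an infinite group acting
properly and cocompactly by isometries on a proper CAT(0) space contains an
element of infinite order. A lift of such an element would generate, together
with $\gamma$, a copy of $\ZZ^2$. If $|\gamma|<1$ this is excluded by
\eqref{e.norm}, so $Z(\gamma)/\langle\gamma\rangle$ is finite.
\end{proof}

The Margulis lemma \cite[\S8]{BGS} provides constants $\mu>0$ and $I\geq1$,
depending only on $n$, with the following property. For each $x\in X$, the
group generated by $\{\gamma:d_\gamma(x)\leq\mu\}$ has a nilpotent subgroup of
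index at most $I$. Put
\[
 \ve=\min\{\mu,1/(2I)\},\qquad \eta=\ve/100,
\]
and let $\Gamma_x$ be the group generated by
$\{\gamma:d_\gamma(x)\leq\ve\}$.

\begin{lem}\label{lem.marg}
The group $\Gamma_x$ is trivial or infinite cyclic.
\end{lem}

\begin{proof}
Suppose that $\gamma\neq1$ and $d_\gamma(x)\leq\ve$. Let $N\subset\Gamma_x$ be
nilpotent of index at most $I$. Some power $\beta=\gamma^l$ with
$1\leq l\leq I$ lies in $N$. Since $|\beta|<1$, the group $Z(\beta)$ is
infinite cyclic. It contains the centre of $N$, which is non-trivial, so some
power $\beta^j\neq1$ is central in $N$. Thus $(g\beta g^{-1})^j=\beta^j$ for
all $g\in N$. Roots are unique in a torsion-free nilpotent group, whence
$N\subset Z(\beta)$ and $\Gamma_x$ is virtually cyclic.
\end{proof}

\subsection{Tubes}

\begin{dfn}
Let $A=\langle a\rangle$ be the centraliser of a non-trivial element $\gamma$
with $|\gamma|<\ve/2$. The \emph{tube} of $A$ is
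\[
 T=\{x\in X:\delta(x)<\ve\},\qquad\text{where}\quad
 \delta=\min_{k\neq0}d_{a^k}.
\]
\end{dfn}

Note that $|a|<\ve/2$, and that $\delta$ is $A$-invariant and $2$-Lipschitz.
If $k\neq0$ and $|a^k|\leq\ve$, then $Z(a^k)$ is a cyclic group containing
$A$. It therefore centralises $\gamma$, and so
\begin{equation}\label{e.cent}
 Z(a^k)=A .
\end{equation}

\begin{lem}\label{lem.tubes}
The tubes of distinct groups are disjoint, and $T/A$ embeds in $M$. There are
finitely many tubes modulo $\Gamma$. Every $x$ with $\iota(x)<\ve/2$ lies in a
tube, and $\iota=\delta$ on $T$.
\end{lem}

\begin{proof}
If $x\in T$, then $d_{a^k}(x)<\ve$ for some $k\neq0$. By Lemma~\ref{lem.marg}
and \eqref{e.cent} we have $\Gamma_x\subset A$, which shows that
$\iota(x)=\delta(x)$. It also shows that $A$ is the centraliser of every
non-trivial element moving $x$ by less than $\ve$. Thus $x$ determines $A$,
and the tubes are disjoint.

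If $g\neq1$ and $gT$ meets $T$, it follows that $gag^{-1}=a^{\pm1}$. Then
$g^2$ is a non-trivial element of $A$ which commutes with $g$. So the sign is
positive and $g\in A$. Hence $T/A$ embeds in $M$.

Since $M$ is compact, only finitely many conjugacy classes have
$|\gamma|<\ve/2$. Finally, if $\gamma\neq1$ and $d_\gamma(x)<\ve/2$, then $x$
lies in the tube of $Z(\gamma)$.
\end{proof}

Fix a tube $T$ and an axis $L$ of $a$. Let $S\cong S^{n-2}\times\RR$ be the
unit normal bundle of $L$. The normal exponential map provides $A$-equivariant
polar coordinates
\[
 X\setminus L\cong S\times(0,\infty)\ni(\theta,r).
\]
We write $\pi:X\setminus L\to S$ for the radial projection and
$z:X\to L\cong\RR$ for the nearest point projection. The map $z$ is
$1$-Lipschitz, and we orient $L$ so that $z(ax)=z(x)+|a|$.

The volume element is $J(\theta,r)\,\rd r\,\rd\theta$, where $\rd\theta$ is an
$A$-invariant measure on $S$. The distance $r$ from $L$ is convex, so
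\begin{equation}\label{e.mono}
 \partial_r\log J=\Delta r\geq0 .
\end{equation}
Each $d_{a^k}$ is convex and attains its minimum along $L$. Consequently each
$d_{a^k}$, and hence also $\delta$, is non-decreasing in $r$.

Because of flat strips, $\delta$ need not be strictly increasing in $r$. We
avoid this difficulty by choosing a level
\[
 s\in[60\eta,70\eta]\setminus|a|\ZZ,
\]
and we put
\[
 T^-=\{\delta<s\},\qquad \Sigma=\{\delta=s\},\qquad
 W=\{|\delta-s|\leq2\eta\}.
\]
Since $\delta=|a|<50\eta$ on $L$, we have
$\Sigma\subset W\subset T\setminus L$.

\begin{lem}\label{lem.graph}
There is a continuous $A$-invariant function $\rho:S\to(0,\infty)$ such that
$\Sigma=\{r=\rho(\theta)\}$ and $T^-=L\cup\{r<\rho(\theta)\}$. The set $W$
deformation retracts onto $\Sigma$. In particular, for $n\geq4$, both $\Sigma$
and $W$ are simply connected.
\end{lem}

\begin{proof}
Only the finitely many $k$ with $|k||a|\leq\ve$ contribute to the set
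$\{\delta\leq\ve\}$. By Lemma~\ref{lem.cent} and \eqref{e.cent}, this set is
compact modulo $A$. So every normal ray leaves it, and therefore meets
$\Sigma$.

Suppose that a ray meets $\Sigma$ twice. Then $\delta=s$ on an interval, so
some $d_{a^k}$ takes the value $s$ at two points of the ray. Being convex and
non-decreasing, it then equals $s$ at $r=0$. This gives $s=|k||a|$, contrary
to the choice of $s$.

Thus along each ray $\delta-s$ has exactly one zero, at which it changes sign.
This defines $\rho$ and shows that it is continuous. Finally, $W$ meets each
ray in an interval containing $\rho(\theta)$, so it retracts radially onto
$\Sigma\cong S^{n-2}\times\RR$.
\end{proof}

\subsection{The Thick Part}

Choose $L$ and $s$ for one tube in each $\Gamma$-orbit, and define
\[
 M_0=M\setminus\bigsqcup T^-/A .
\]

\begin{lem}\label{lem.thick}
The set $M_0$ is non-empty, compact and connected, and $\iota\geq50\eta$ on
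$M_0$. In particular $\Vol(M)\geq C^{-1}$.
\end{lem}

\begin{proof}
The bound on $\iota$ follows from Lemma~\ref{lem.tubes}. The finitely many
sets $T^-/A$ are open and have disjoint closures. Their boundaries $\Sigma/A$
are connected and lie in $M_0$. So $M_0$ is non-empty, and any separation of
$M_0$ into two closed sets would extend to a separation of $M$. The volume
bound holds because $M$ contains an embedded ball of radius $\eta$ and
$\sec\leq0$.
\end{proof}

\section{The Radius of a Tube}\label{sec.radius}

Throughout this section we consider a single tube $T$, with the notation
introduced above.

\begin{prop}\label{prop.radius}
If $n\geq4$, then $\max\rho\leq C\Vol(T/A)$.
\end{prop}

\subsection{Two Graphs}

Call a subset of $X$ \emph{separated} if distinct points of it are at distance
at least $\eta$. Since $\delta\geq58\eta$ on $W$, every $A$-orbit in $W$ is
separated. Let $P_0$ be a maximal $A$-invariant separated subset of $\Sigma$,
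and extend it to a maximal $A$-invariant separated subset $P_1$ of $W$. By
maximality, the balls of radius $\eta$ about $P_0$ cover $\Sigma$, and those
about $P_1$ cover $W$.

\begin{dfn}
The graph $\wt G_0$ has vertex set $P_0$, two distinct vertices being joined
when their distance is less than $2\eta$. The graph $\wt G_1$ has vertex set
$P_1$, two distinct vertices being joined when their distance is less than
$3\eta$. We put $G_i=\wt G_i/A$.
\end{dfn}

Thus $\wt G_0\subset\wt G_1$, and both graphs are connected because $\Sigma$
and $W$ are. The group $A$ acts freely on them, so the covering
$\wt G_1\to G_1$ determines a homomorphism
\[
 w:H_1(G_1;\ZZ)\longrightarrow\ZZ .
\]
A closed walk $c$ lifts to a walk from a vertex $p$ to $a^{w(c)}p$. The
restriction of $w$ to $H_1(G_0;\ZZ)$ is surjective, since $\wt G_0$ is
connected. We regard homology classes of a graph as $1$-cycles, and write
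$\|c\|$ for the sum of the absolute values of the coefficients of $c$.

Let $m$ and $e$ be the numbers of vertices and edges of $G_1$. The balls of
radius $\eta/2$ about the points of $P_1$ are disjoint and lie in $T$. Each
has at least the Euclidean volume. Moreover, the degrees of the vertices are
at most $C$, by Bishop's inequality. Hence
\begin{equation}\label{e.count}
 m+e\leq C\Vol(T/A).
\end{equation}

By a \emph{triangle} we mean the image in $G_1$ of a closed walk of length
three in $\wt G_1$. A triangle $\Delta$ satisfies $\|\Delta\|\leq3$ and
$w(\Delta)=0$. The next lemma is the only point at which we need $n\geq4$.

\begin{lem}\label{lem.tri}
Every integral cycle $c$ in $G_0$ with $w(c)=0$ is an integral combination of
triangles.
\end{lem}

\begin{proof}
As $G_0$ is connected, $c$ is represented by a closed walk, and this lifts to
a closed walk in $\wt G_0$. Realise its edges by geodesic segments in $X$.
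Each point of such a segment is at distance less than $\eta$ from an endpoint,
so the resulting loop lies in $W$. By Lemma~\ref{lem.graph} it extends to a
continuous map $\psi$ from a disc into $W$.

Triangulate the disc so that the vertices of the walk are among the boundary
vertices, and so that the image of each simplex has diameter less than $\eta$.
To each vertex $y$ of the triangulation assign a point of $P_1$ at distance
less than $\eta$ from $\psi(y)$. For a boundary vertex, we choose a nearest
endpoint of the segment on which it lies. Adjacent vertices are then sent to
points at distance less than $3\eta$, which are equal or adjacent in
$\wt G_1$. The boundary of the disc is sent to the original walk, with some
vertices repeated. Summing the boundaries of the oriented $2$-simplices and
projecting to $G_1$ proves the lemma.
\end{proof}

\subsection{A Small Cross-Section}

Choose a spanning tree of $G_0$ and lift it to a tree in $\wt G_0$, with
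vertex set $V$. Fix $v_0\in V$. Then
\begin{equation}\label{e.tree}
 d(v_0,v)\leq2\eta(m-1)\qquad\text{for }v\in V .
\end{equation}
Every point of $P_0$ is uniquely of the form $a^kv$ with $v\in V$, and we put
$\phi(a^kv)=k$. Define
\[
 K=\max\{|\phi(p)-\phi(q)|:p,q\text{ adjacent in }\wt G_0\}.
\]
We have $K\geq1$, because $\wt G_0$ is connected. An edge which realises the
maximum closes up, through the spanning tree, to a simple cycle $c$ in $G_0$.
When it is suitably oriented,
\begin{equation}\label{e.cycle}
 w(c)=K,\qquad\|c\|\leq m .
\end{equation}

The integer $K$ may be exponentially large in $m$. Nevertheless, all the
powers of $a$ up to the $K$-th move $v_0$ by a distance which is linear in
$m+e$.

\begin{lem}\label{lem.round}
For $0\leq k\leq K$ we have $d(v_0,a^kv_0)\leq9\eta(m+e)$.
\end{lem}

\begin{proof}
Choose an integral cycle $c'$ in $G_0$ with $w(c')=k$. Lemma~\ref{lem.tri}
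applies to $Kc'-kc$, so $c'-(k/K)c$ lies in the real span of the triangles.
This span has dimension at most $e$. We may therefore write
\[
 c'-\frac kK\,c=\sum_{i=1}^{N}t_i\Delta_i,\qquad N\leq e,
\]
with triangles $\Delta_i$ and real numbers $t_i$. Consider
\[
 c''=c'-\sum_i\lfloor t_i\rfloor\Delta_i
 =\frac kK\,c+\sum_i\big(t_i-\lfloor t_i\rfloor\big)\Delta_i .
\]
The first expression shows that $c''$ is an integral cycle in $G_1$ with
$w(c'')=k$. The second, together with \eqref{e.cycle}, shows that
$\|c''\|\leq m+3e$.

Form a directed multigraph from the edges of $c''$, taken with their
directions and multiplicities, and the edges of a spanning tree of $G_1$,
taken once in each direction. It is connected, and the in-degree equals the
out-degree at every vertex. So it has an Euler circuit based at the image of
$v_0$. This circuit represents $c''$ and has length at most $3m+3e$. It lifts
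to a walk from $v_0$ to $a^kv_0$, each edge of which has length less than
$3\eta$.
\end{proof}

\begin{rmk}
The rounding above is the classical bound for the covering radius of a
lattice. Lemma~\ref{lem.round} is in the spirit of Burago's theorem
\cite{Burago} that a periodic metric differs from its stable norm by a bounded
amount. What matters here is that the error is linear in the size of the
graph.
\end{rmk}

\begin{proof}[Proof of Prop.~\ref{prop.radius}]
Cover $\Sigma$ by the two relatively open sets
\[
 U_+=\Sigma\cap\bigcup_{\phi(p)\geq0}B(p,\eta),\qquad
 U_-=\Sigma\cap\bigcup_{\phi(p)<0}B(p,\eta),
\]
where $p$ runs over $P_0$. A point of $U_+\cap U_-$ lies in
$B(p,\eta)\cap B(q,\eta)$ with $\phi(q)<0\leq\phi(p)$. Then $p$ and $q$ are
adjacent in $\wt G_0$, so $p=a^kv$ with $0\leq k<K$ and $v\in V$. By
Lemma~\ref{lem.round} and \eqref{e.tree},
\begin{equation}\label{e.small}
 U_+\cap U_-\subset B:=B\big(v_0,11\eta(m+e)\big).
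\end{equation}

The map $\pi:\Sigma\to S$ is a homeomorphism. Each sphere
$\Sigma_t=\Sigma\cap\{z=t\}$ therefore represents a generator of
$H_{n-2}(\Sigma;\ZZ)\cong\ZZ$, and we orient these spheres consistently. Since
$V$ is finite and $z(a^kv)=z(v)+k|a|$, for large $t$ we have
$\Sigma_t\subset U_+$ and $\Sigma_{-t}\subset U_-$. The two spheres are
homologous in $\Sigma$. By the exactness of the Mayer--Vietoris sequence
\[
 H_{n-2}(U_+\cap U_-)\longrightarrow H_{n-2}(U_+)\oplus H_{n-2}(U_-)
 \longrightarrow H_{n-2}(\Sigma),
\]
their classes come from a class in $U_+\cap U_-$. It follows that the
restriction of $\pi$ to $U_+\cap U_-$ is non-zero on $H_{n-2}$.

If $B$ were disjoint from $L$, then by \eqref{e.small} this restriction would
extend to the contractible set $B$, which is impossible. Hence
$d(v_0,L)\leq11\eta(m+e)$. By \eqref{e.tree}, every point of $\Sigma$ is
within $2\eta m$ of the orbit $Av_0$. Thus $\max\rho\leq13\eta(m+e)$, and the
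result follows from \eqref{e.count}.
\end{proof}

\subsection{Extremal and Low-Dimensional Examples}\label{sec.ex}

The following examples are not used in the proof of Theorem~\ref{main}. By
Cheeger's inequality, it is enough in each case to bound $\lambda_1$ from
above.

\begin{ex}[The power of the volume]
In every dimension there is a closed hyperbolic manifold $N$ with a smooth map
$\alpha:N\to\RR/\ZZ$ which is surjective on fundamental groups
\cite{Millson}. On the associated cyclic cover $N_j$ of degree $j\geq2$, the
map lifts to $\alpha_j:N_j\to\RR/j\ZZ$. The function
$\exp(2\pi i\alpha_j/j)$ has modulus one. It has mean zero, because a
generator of the deck group multiplies it by a non-trivial root of unity.
Hence $\lambda_1(N_j)=O(j^{-2})$, while $\Vol(N_j)=j\Vol(N)$ and
$\tau(N_j)=1$.
\end{ex}

\begin{ex}[The power of $\tau$]
The flat torus $M=(\RR/t\ZZ)^{n-1}\times\RR/\ell\ZZ$, with
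$t\leq\min\{1,\ell\}$, has $\tau(M)=t$ and
$\lambda_1(M)\Vol(M)^2=4\pi^2t^{2n-2}$.
\end{ex}

\begin{ex}[Dimensions two and three]
Surfaces were mentioned in the Introduction. In dimension three we use Dehn
filling, as Gromov did to obtain unbounded diameter \cite[\S5.7]{Gromov}.

Let $N$ be an orientable hyperbolic $3$-manifold of finite volume with one
cusp, on which the metric is $\rd t^2+e^{-2t}g_0$ for $t\geq0$. Choose a
smooth function $b\geq1$ on $[0,\infty)$ which equals $1$ near $0$ and near
$\infty$, satisfies $-\frac12\leq b'\leq1$, and is at least $j$ on some
interval of length $j$. Replace $e^{-t}$ by
\[
 f(t)=\exp\Big(-\int_0^t\frac{\rd t'}{b(t')}\Big).
\]
The sectional curvatures then lie between $-1/b^2$ and $-(1+b')/b^2$, and so
in $[-2,0)$. Since $b\leq1+t$, we have $f\leq(1+t)^{-1}$, so the volume is
bounded independently of $j$. On the chosen interval $f$ varies by a bounded
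factor. There are therefore two functions of $t$, with disjoint supports in
this interval, whose Rayleigh quotients are $O(j^{-2})$.

For large $t$ the metric is again that of a cusp of $N$. The hyperbolic Dehn
fillings of $N$ along long slopes have volume less than $\Vol(N)$ and converge
smoothly to $N$ on compact sets \cite{Thurston}. We may therefore close up the
end with a solid torus taken from one of them, interpolating the metrics over
a compact collar. This gives closed $3$-manifolds with $-3\leq\sec<0$, bounded
volume and $\lambda_1=O(j^{-2})$. After rescaling, they show that
Corollary~\ref{cor} fails for $n=3$.
\end{ex}

\section{Proof of the Isoperimetric Inequality}\label{sec.proof}

We return to the normalisation \eqref{e.norm}. Let $R$ be the largest value of
$\rho$ over all the tubes, with $R=0$ if there are none. We shall prove the
following Poincar\'e inequality.

\begin{thm}\label{thm.poincare}
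For every smooth function $f$ on $M$ there is a constant $\alpha$ such that
\begin{equation}\label{e.poincare}
 \int_M|f-\alpha|\leq C\big(\Vol(M)+R\big)\int_M|\nabla f| .
\end{equation}
\end{thm}

We begin on the thick part, where we use the familiar discretisation by a net
(compare \cite{DR}). The form of the conclusion is important. We split
$f-\alpha$ into a bounded part and an integrable part, and neither bound
involves the volume.

\begin{lem}\label{lem.split}
There are constants $\alpha$ and $\beta$, with
$0\leq\beta\leq C\int_M|\nabla f|$, such that the function
$u=\max\{|f-\alpha|-\beta,0\}$ satisfies
\[
 \int_{M_0}u\leq C\int_M|\nabla f| .
\]
\end{lem}

\begin{proof}
Let $Q$ be a maximal subset of $M_0$ whose points are at mutual distance at
least $\eta$. The balls $B(q,\eta)$, for $q\in Q$, cover $M_0$. By
Lemma~\ref{lem.thick} and the Rauch comparison theorem, the exponential map at
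$q$ identifies $B(q,3\eta)$ with a Euclidean ball, with bi-Lipschitz constant
at most $2$. By volume comparison, no point lies in more than $C$ of the balls
$B(q,3\eta)$.

Let $f_q$ be the mean of $f$ over $B(q,\eta)$. Recalling that $\eta$ depends
only on $n$, we obtain from the Euclidean Poincar\'e inequality
\begin{equation}\label{e.local}
 \int_{B(q,3\eta)}|f-f_q|\leq C\int_{B(q,3\eta)}|\nabla f| .
\end{equation}
If $q'\in Q$ and $d(q,q')<2\eta$, then $B(q',\eta)\subset B(q,3\eta)$, and so
\begin{equation}\label{e.step}
 |f_{q'}-f_q|\leq C\int_{B(q,3\eta)}|\nabla f| .
\end{equation}

Fix $q_0\in Q$ and put $\alpha=f_{q_0}$. As $M_0$ is connected, each $q\in Q$
is joined to $q_0$ by a chain of distinct points of $Q$ in which consecutive
points are at distance less than $2\eta$. Summing \eqref{e.step} along the
chain, and using the bounded overlap of the balls, gives
\[
 \beta:=\max_{q\in Q}|f_q-\alpha|\leq C\int_M|\nabla f| .
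\]
With this choice of $\beta$ we have $u\leq|f-f_q|$ for every $q$. It remains
to integrate this over $B(q,\eta)$, apply \eqref{e.local}, and sum over $Q$.
\end{proof}

For a tube $T$, consider the collar
\[
 \Omega=\{\rho(\theta)\leq r\leq\rho(\theta)+\eta\}.
\]
On $\Omega$ we have $s\leq\delta\leq s+2\eta$. Hence
$\Omega\subset T\setminus T^-$, and $\Omega/A\subset M_0$.

\begin{lem}\label{lem.radial}
If $u\geq0$ is a Lipschitz function on $M$, then
\[
 \int_{T^-/A}u\leq R\Big(\frac1\eta\int_{\Omega/A}u
 +\int_{T/A}|\nabla u|\Big).
\]
\end{lem}

\begin{proof}
Fix $\theta$ and omit it from the notation. For
$0<r\leq\rho\leq t\leq\rho+\eta$ we have
$u(r)\leq u(t)+\int_r^t|\partial_ru|$. Multiply this by $J(r)$. Since $J$ is
non-decreasing by \eqref{e.mono}, we obtain
\[
 u(r)J(r)\leq u(t)J(t)+\int_0^{\rho+\eta}|\partial_ru|\,J .
\]
Now average over $t\in[\rho,\rho+\eta]$, integrate over $r\in(0,\rho)$, and
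use $\rho\leq R$. The lemma follows on integrating over $\theta\in S/A$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm.poincare}]
Let $\alpha$, $\beta$ and $u$ be as in Lemma~\ref{lem.split}. Then $u$ is
Lipschitz, and $|\nabla u|\leq|\nabla f|$ almost everywhere. The sets $T/A$
are disjoint in $M$ and the collars lie in $M_0$. Summing
Lemma~\ref{lem.radial} over the tubes therefore gives
\[
 \int_Mu\leq\Big(1+\frac R\eta\Big)\int_{M_0}u+R\int_M|\nabla f|
 \leq C(1+R)\int_M|\nabla f| .
\]
Since $|f-\alpha|\leq\beta+u$, we conclude that
\[
 \int_M|f-\alpha|\leq\beta\Vol(M)+\int_Mu
 \leq C\big(\Vol(M)+1+R\big)\int_M|\nabla f| .
\]
The term $1$ is absorbed into $\Vol(M)$ by Lemma~\ref{lem.thick}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
As explained in \S\ref{sec.prelim}, we may assume that $\tau(M)=1$. By
Proposition~\ref{prop.radius} and Lemma~\ref{lem.tubes} we have
$R\leq C\Vol(M)$.

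Let $E\subset M$ be open with smooth boundary. Choose smooth functions $f_j$
which converge in $L^1$ to its characteristic function $\chi_E$, and for which
$\int|\nabla f_j|\to\Area(\partial E)$. Applying \eqref{e.poincare} to $f_j$
and passing to the limit, we find
\[
 \min\{\Vol(E),\Vol(M\setminus E)\}
 =\inf_{\alpha\in\RR}\int_M|\chi_E-\alpha|
 \leq C\Vol(M)\Area(\partial E).
\]
This is the first inequality in \eqref{e.main}. The second follows from it by
Cheeger's inequality.
\end{proof}

\end{document}
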